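\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{conjecture}[lemma]{Conjecture}

\newcommand{\e}{\mathrm{e}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\FF}{\mathcal{F}}
\newcommand{\norm}[1]{\lVert #1\rVert}
\DeclareMathOperator{\rk}{rk}

\title{The Number of Low-Degree and Resilient Boolean Functions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We determine the doubly exponential growth rate of the number of Boolean functions of given degree over any fixed alphabet, and of the number of resilient and correlation-immune functions of any order. The proofs combine a gluing argument, a level-by-level encoding, and the reverse Minkowski theorem.
\end{abstract}

\section{Introduction}

\subsection{Degree, resilience, and orthogonal arrays}

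Fix an integer $q\ge2$ and let $Q=\{0,1,\ldots,q-1\}$. The degree of a function $f\colon Q^n\to\RR$ is the least $d$ such that $f$ is a sum of functions that each depend on at most $d$ coordinates. For $q=2$, this is the degree of the real multilinear polynomial that represents $f$. A function is Boolean if its values lie in $\{0,1\}$. For example, $x_1x_2+(1-x_1)x_3$ is a Boolean function of degree~2 on $\{0,1\}^3$. More generally, a decision tree of depth $d$ computes a Boolean function of degree at most $d$.

Boolean functions of low degree are scarce. Nisan and Szegedy~\cite{NS} showed that, for $q=2$, such a function depends on at most $d2^{d-1}$ coordinates, and Chiarelli, Hatami, and Saks~\cite{CHS} improved this to $O(2^d)$. Here, we ask how many of these functions there are.

The same question occurs in cryptography and in design theory. A Boolean function on $\{0,1\}^n$ is \emph{correlation-immune of order $k$} if its mean does not change when any $k$ of its coordinates are fixed~\cite{Siegenthaler}. It is \emph{$k$-resilient} if, in addition, this mean is $1/2$. The supports of the nonzero correlation-immune functions of order $k$ are the binary orthogonal arrays of strength $k$ without repeated rows~\cite{CCCS}. A function is $k$-resilient precisely when its sum modulo~2 with the parity function has degree at most $n-k-1$. Thus high order corresponds to low degree, and we work with degree throughout.

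\subsection{Asymptotic enumeration}

Write $N_q(n,d)$ for the number of Boolean functions on $Q^n$ of degree at most $d$. Every function of $d$ coordinates has degree at most $d$. On the other hand, when $q=2$ the Fourier coefficients of a Boolean function of degree $d$ are multiples of $2^{-d}$, so at most $4^d$ of them are nonzero (see~\cite{ODonnell}). These observations give the following standard bounds.

\begin{theorem}\label{thm:old}
For $n\ge d\ge2$, we have $2^d\le\log_2N_2(n,d)=O(d\,4^d\ln n)$.
\end{theorem}

Allowing all decision trees of depth $d$ gains at most a factor $O(\ln n)$ in the lower bound. The enumeration of orthogonal arrays by Kuperberg, Lovett, and Peled~\cite{KLP} raises its base from $2$ to $2+c$, for a small constant $c>0$. As far as we know, the correct base has not been determined before. We show that it is~$4$.

\begin{theorem}\label{thm:binary}
Uniformly for $2d\le n\le\exp(2^d)$,
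\[
\log_2\log_2N_2(n,d)=2d+O\bigl(\sqrt{d\ln d}\bigr)\qquad\text{as }d\to\infty.
\]
\end{theorem}

This is a special case of our main result, which covers every alphabet and every number of variables.

\begin{theorem}\label{thm:main}
For fixed $q\ge2$ and all $n\ge d\ge2$,
\[
\ln N_q(n,d)=\Bigl(q^{\min\{n,\;qd/(q-1)\}}+q^d\ln n\Bigr)\exp\Bigl(O\bigl(\sqrt{d\ln d}\bigr)\Bigr).
\]
\end{theorem}

Here the $O$-term may have either sign, and its implied constant depends only on $q$. The base that replaces $4$ is therefore $q^{q/(q-1)}$; over a ternary alphabet it is $3\sqrt3$.

For the lower bound, we add one variable at a time. Any $q$ functions of degree at most $d$ that share their terms of degree $d$ can be glued into a function of degree at most $d$ in one more variable. Convexity shows that there are many such $q$-tuples until $n$ is close to $qd/(q-1)$.

For the upper bound, we reveal the orthogonal components of a function from the highest level downwards. Each component is confined to a translate of a lattice, while the squared norms of all components sum to at most~1. For $q=2$ these lattices have rank one, which is the situation behind Theorem~\ref{thm:old}. For $q\ge3$ their rank is exponential in the level. We use symmetry to show that they have no dense sublattices, and then count their short vectors with a theorem of Regev and Stephens-Davidowitz~\cite{RSD}.

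\subsection{Resilient functions and learning}

Write $R(n,k)$ and $C(n,k)$ for the numbers of functions on $\{0,1\}^n$ that are $k$-resilient and correlation-immune of order $k$, respectively. Canfield, Gao, Greenhill, McKay, and Robinson~\cite{CGGMR}, extending work of Denisov, found asymptotic formulas for $k$ up to a small multiple of $n/\ln n$. The results of~\cite{KLP} reach a small multiple of $n$. At the other extreme, $R(n,k)$ is polynomial in $n$ when $n-k$ is fixed, by~\cite{NS}.

Much less is known in between. For the median order $k=n/2$, Potapov~\cite{Potapov} constructed $n^{(1+o(1))2^{n/2-2}}$ resilient functions, which gives $\log_2\log_2R(n,n/2)\ge(1/2+o(1))n$. We show that the correct constant at this order is~$1$, and we determine it for all other orders.

\begin{theorem}\label{thm:resilient}
Uniformly for $0\le k\le n-1$, both $\log_2\log_2R(n,k)$ and $\log_2\log_2C(n,k)$ are equal to
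\[
\min\{n,\,2(n-k)\}+O\bigl(\sqrt{n\ln n}\bigr)\qquad\text{as }n\to\infty.
\]
\end{theorem}

Our bounds also determine how hard it is to learn a Boolean function of low degree. Let $L(n,d)$ be the least $T$ for which there is a randomised algorithm with the following property. For every Boolean function $f$ on $\{0,1\}^n$ of degree at most $d$, it reads at most $T$ values of $f$, possibly adaptively, and with probability at least $1/2$ it outputs a Boolean function that differs from $f$ on at most a $1/32$ fraction of the points. Eskenazis, Ivanisvili, and Streck~\cite{EIS} used decision trees to prove a lower bound of order $2^d\ln n$ for learning low-degree functions when $n$ is large.

\begin{theorem}\label{thm:learning}
Uniformly for $2d\le n\le\exp(2^d)$,
\[
\log_2L(n,d)=2d+O\bigl(\sqrt{d\ln d}\bigr)\qquad\text{as }d\to\infty.
\]
The upper bound is achieved by reading $f$ at uniformly random points.
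\end{theorem}

\subsection{The remainder of the paper}

Section~\ref{sec:prelim} collects two expansions of a function on $Q^n$. In Section~\ref{sec:few}, we construct many functions of low degree by gluing. In Section~\ref{sec:many}, we prove the upper bound by counting lattice points, and deduce Theorems~\ref{thm:binary} and~\ref{thm:main}. Theorems~\ref{thm:resilient} and~\ref{thm:learning} follow in Section~\ref{sec:applications}. We close with a discussion of the error term.

\section{Preliminaries}\label{sec:prelim}

We write $[n]=\{1,\ldots,n\}$ and $Q^*=Q\setminus\{0\}$, and we put
\[
p=1-\frac1q\qquad\text{and}\qquad\kappa=q^{1/p}=q^{q/(q-1)}.
\]
Implied constants may depend on $q$. The set $Q^n$ carries the uniform probability measure, and $\langle f,g\rangle=\mathsf E[fg]$. In particular, $\norm f\le1$ if $f$ is Boolean.

For $b\in Q$, let $e_b\colon Q\to\RR$ be the indicator function of $b$, and let $u_b=e_b-1/q$. For $S\subseteq[n]$ and $a\in(Q^*)^S$, define
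\[
e_{S,a}(x)=\prod_{i\in S}e_{a_i}(x_i)\qquad\text{and}\qquad u_{S,a}(x)=\prod_{i\in S}u_{a_i}(x_i).
\]
Both $\{1\}\cup\{e_b:b\in Q^*\}$ and $\{1\}\cup\{u_b:b\in Q^*\}$ are bases of $\RR^Q$. Hence, for each $T\subseteq[n]$, the functions $e_{S,a}$ with $S\subseteq T$ form a basis of the space of functions that depend only on the coordinates in $T$, and so do the functions $u_{S,a}$ with $S\subseteq T$.

The first basis gives a unique expansion $f=\sum_{S,a}c_{S,a}(f)\,e_{S,a}$. By inclusion--exclusion,
\begin{equation}\label{eq:coeff}
c_{S,a}(f)=\sum_{T\subseteq S}(-1)^{|S\setminus T|}f(a^T),
\end{equation}
where $a^T\in Q^n$ agrees with $a$ on $T$ and is zero elsewhere. In particular, an integer-valued function has integer coefficients.

For the second basis, let $W_S$ be the span of $\{u_{S,a}:a\in(Q^*)^S\}$. Since each $u_b$ has mean zero, the spaces $W_S$ are pairwise orthogonal. We write $f_S$ for the orthogonal projection of $f$ on $W_S$, so that
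\[
f=\sum_Sf_S\qquad\text{and}\qquad\norm f^2=\sum_S\norm{f_S}^2.
\]
This is the Efron--Stein decomposition (see~\cite[Chapter~8]{ODonnell}). A function $f$ has degree at most $d$ if and only if $c_{S,a}(f)=0$ whenever $|S|>d$, and also if and only if $f_S=0$ whenever $|S|>d$.

\begin{lemma}\label{lemma:top}
If $f$ has degree at most $\ell$ and $|S|=\ell$, then $f_S=\sum_ac_{S,a}(f)\,u_{S,a}$.
\end{lemma}

\begin{proof}
Substituting $e_b=u_b+1/q$ shows that $e_{T,a}-u_{T,a}$ lies in the sum of the spaces $W_{T'}$ with $T'\subsetneq T$. So if $|T|\le\ell$, then the projection of $e_{T,a}$ on $W_S$ is $u_{S,a}$ when $T=S$, and zero otherwise.
\end{proof}

\begin{lemma}\label{lemma:support}
A nonzero function of degree at most $d$ is nonzero with probability at least $q^{-d}$.
\end{lemma}

\begin{proof}
Choose $(S,a)$ with $c_{S,a}(f)\ne0$ and $|S|$ as large as possible. However the coordinates outside $S$ are fixed, the resulting function on $Q^S$ has coefficient $c_{S,a}(f)$ at $e_{S,a}$. It is therefore nonzero at one or more of its $q^{|S|}\le q^d$ points.
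\end{proof}

\section{Functions of few variables}\label{sec:few}

In this section, we prove the lower bounds that are needed for Theorem~\ref{thm:main}.

\subsection{Gluing}

Concatenation is a standard way to build resilient functions, and the binary case of the criterion used below appears, in that language, in~\cite{CCCS}. Counting tuples of parallel layers that share a statistic by means of H\"older's inequality is a device that was used for subcube partitions by Guo, Kuang, and Wang~\cite[Lemma~2.3]{GKW}; see also the reflection inequality of Deng~\cite[Lemma~2.2]{Deng}.

\begin{lemma}\label{lemma:glue}
For $n\ge d\ge1$,
\[
\log_2N_q(n+1,d)\ge q\log_2N_q(n,d)-(d+1)\binom nd(q-1)^{d+1}.
\]
\end{lemma}

\begin{proof}
For a Boolean function $f$ on $Q^n$ of degree at most $d$, let $\tau(f)$ be the list of all coefficients $c_{S,a}(f)$ with $|S|=d$. By~\eqref{eq:coeff}, each of them is an integer of absolute value at most $2^{d-1}$. Hence the number $K$ of lists that occur satisfies
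\[
\log_2K\le\binom nd(q-1)^d\log_2(2^d+1)\le(d+1)\binom nd(q-1)^d.
\]

Suppose that $f_0,\ldots,f_{q-1}$ are Boolean functions of degree at most $d$ with the same list. Define a Boolean function on $Q^{n+1}$ by $F(x,y)=f_y(x)$. Then
\[
F(x,y)=f_0(x)+\sum_{b\in Q^*}e_b(y)\bigl(f_b(x)-f_0(x)\bigr).
\]
Each difference $f_b-f_0$ has degree at most $d-1$, so $F$ has degree at most $d$. Distinct $q$-tuples give distinct functions $F$. If $m_1,\ldots,m_K$ are the numbers of functions with each of the $K$ lists, it follows by convexity that
\[
N_q(n+1,d)\ge\sum_{j=1}^Km_j^q\ge\frac{N_q(n,d)^q}{K^{q-1}}.\qedhere
\]
\end{proof}

Let $E(n,d)$ be the number of words in $Q^n$ with more than $d$ nonzero letters. This is the codimension of the space of functions of degree at most $d$. The next proposition says that each of the corresponding linear conditions costs at most $d+1$ bits.

\begin{proposition}\label{prop:bits}
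For $n\ge d\ge1$, we have $\log_2N_q(n,d)\ge q^n-(d+1)E(n,d)$.
\end{proposition}

\begin{proof}
Equality holds for $n=d$. Distinguishing words by their first $n$ letters gives
\[
E(n+1,d)=qE(n,d)+\binom nd(q-1)^{d+1},
\]
so the claim follows from Lemma~\ref{lemma:glue} by induction on $n$.
\end{proof}

\subsection{Lower bound}

For $d\ge1$, define
\begin{equation}\label{eq:n0}
n_0(d)=\max\left\{d,\ \left\lfloor\frac{d-\sqrt{d\ln(2d+2)}}p\right\rfloor\right\}.
\end{equation}
Note that $n_0(d)\le d/p\le2d$, and that $n_0(d)=d/p-O(\sqrt{d\ln d})$ for $d\ge2$.

\begin{lemma}\label{lemma:lower}
For $n\ge d\ge1$, we have $\log_2N_q(n,d)\ge\frac12q^{\min\{n,n_0(d)\}}$.
\end{lemma}

\begin{proof}
Let $m=\min\{n,n_0(d)\}$. Since $N_q(n,d)$ is nondecreasing in $n$, it suffices to bound $N_q(m,d)$. If $m=d$, then $\log_2N_q(m,d)=q^m$. Otherwise $d-pm\ge\sqrt{d\ln(2d+2)}$ and $m\le2d$. The number of nonzero letters of a random word in $Q^m$ is binomial with parameters $m$ and $p$, so Hoeffding's inequality gives
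\[
q^{-m}E(m,d)\le\exp\left(-\frac{2(d-pm)^2}m\right)\le\frac1{2d+2}.
\]
Now apply Proposition~\ref{prop:bits}.
\end{proof}

The second term in Theorem~\ref{thm:main} comes from the familiar address functions.

\begin{lemma}\label{lemma:address}
For $n\ge d\ge2$, we have $q^d\ln n=O\bigl(\ln d\cdot\ln N_q(n,d)\bigr)$.
\end{lemma}

\begin{proof}
If $n<d^2$, this follows from $N_q(n,d)\ge2^{q^d}$. Suppose that $n\ge d^2$. Each map $\varphi\colon Q^{d-1}\to\{d,\ldots,n\}$ gives a Boolean function
\[
x\longmapsto e_0\bigl(x_{\varphi(x_1,\ldots,x_{d-1})}\bigr)
\]
of degree at most $d$, and distinct maps give distinct functions. Therefore $\ln N_q(n,d)\ge q^{d-1}\ln(n-d+1)\ge\frac12q^{d-1}\ln n$.
\end{proof}

\section{Functions of many variables}\label{sec:many}

In this section, we prove the upper bound and complete the proof of Theorem~\ref{thm:main}.

\subsection{Lattices}

A lattice is a discrete subgroup $\Lambda$ of a Euclidean space. Its determinant $\det\Lambda$ is the square root of the Gram determinant of a basis, with $\det\{0\}=1$. A sublattice is any subgroup, and it is primitive if it contains every point of $\Lambda$ in its real span. For $\alpha>0$, write
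\[
\Theta_\Lambda(\alpha)=\sum_{v\in\Lambda}\e^{-\alpha\norm v^2}.
\]
A Gaussian has positive Fourier transform, so Poisson summation shows that
\begin{equation}\label{eq:coset}
\sum_{v\in w+\Lambda}\e^{-\alpha\norm v^2}\le\Theta_\Lambda(\alpha)
\end{equation}
for every $w$ in the span of $\Lambda$. We use the reverse Minkowski theorem in the following form.

\begin{theorem}[{\cite[Theorem~1.2]{RSD}}]\label{thm:rsd}
There is an absolute constant $C_0$ with the following property. If $\Lambda$ is a lattice of rank $r\ge1$ all of whose sublattices have determinant at least~$1$, then $\Theta_\Lambda\bigl(C_0\ln^2(2r)\bigr)\le3/2$.
\end{theorem}

The hypothesis can be checked by symmetry. The next lemma is a known consequence of the canonical filtration of a lattice~\cite{Grayson}; we include the short proof.

\begin{lemma}\label{lemma:stable}
Let $\Lambda$ be a nonzero lattice that is preserved by a group $G$ of linear isometries acting irreducibly on its span. Then every nonzero sublattice $\Gamma$ satisfies $(\det\Gamma)^{1/\rk\Gamma}\ge(\det\Lambda)^{1/\rk\Lambda}$.
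\end{lemma}

\begin{proof}
The determinant of a sublattice of rank $j$ is the norm of a nonzero vector in the lattice $\bigwedge^j\Lambda$. Hence $(\det\Gamma)^{1/\rk\Gamma}$ attains a minimum $\mu>0$ over the nonzero sublattices. Call $\Gamma$ extremal if it attains this minimum. Extremal sublattices are primitive.

Let $\Gamma_1$ and $\Gamma_2$ be extremal. Let $P_1$ and $P_0$ be the orthogonal projections on the orthogonal complements of $\Gamma_1$ and of $\Gamma_1\cap\Gamma_2$, respectively. By primitivity,
\[
\det(\Gamma_1+\Gamma_2)=\det\Gamma_1\cdot\det P_1\Gamma_2
\quad\text{and}\quad
\det\Gamma_2=\det(\Gamma_1\cap\Gamma_2)\cdot\det P_0\Gamma_2.
\]
The lattices $P_0\Gamma_2$ and $P_1\Gamma_2=P_1P_0\Gamma_2$ have the same rank, and $P_1$ does not increase volumes. Therefore
\[
\det(\Gamma_1+\Gamma_2)\le\frac{\det\Gamma_1\det\Gamma_2}{\det(\Gamma_1\cap\Gamma_2)}
\le\mu^{\rk\Gamma_1+\rk\Gamma_2-\rk(\Gamma_1\cap\Gamma_2)}=\mu^{\rk(\Gamma_1+\Gamma_2)},
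\]
so $\Gamma_1+\Gamma_2$ is extremal.

Now let $\Gamma$ be extremal of maximum rank. For each $g\in G$, the sublattice $\Gamma+g\Gamma$ is extremal, and so has the same rank as $\Gamma$. Thus the span of $\Gamma$ is $G$-invariant. By irreducibility $\Gamma$ has full rank, and by primitivity $\Gamma=\Lambda$.
\end{proof}

For $S\subseteq[n]$, let $\Lambda_S\subseteq W_S$ be the lattice with basis $\{u_{S,a}:a\in(Q^*)^S\}$. The constant $\kappa$ enters through the determinant of this lattice. Put
\[
\beta_d=C_0\ln^2(2q^d)\,\kappa^d.
\]

\begin{lemma}\label{lemma:theta}
If $|S|\le d$ and $s\ge1$, then $\Theta_{\Lambda_S}(s\beta_d)\le1+2^{-s}$.
\end{lemma}

\begin{proof}
Let $\ell=|S|$, so that $\Lambda_S$ has rank $r=(q-1)^\ell$. The Gram matrix of $u_1,\ldots,u_{q-1}$ is $q^{-1}I-q^{-2}J$, where $J$ is the all-ones matrix of order $q-1$. Its eigenvalues are $q^{-2}$, once, and $q^{-1}$, with multiplicity $q-2$. Their geometric mean is $q^{-q/(q-1)}=\kappa^{-1}$. The Gram matrix of $\Lambda_S$ is the $\ell$th tensor power of this matrix, so
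\[
(\det\Lambda_S)^{2/r}=\kappa^{-\ell}.
\]

Let the group $\operatorname{Sym}(Q)^S$ act by permuting the letters in each coordinate of $S$. It acts by isometries, and it preserves $\Lambda_S$ because $u_0=-\sum_{b\in Q^*}u_b$. The action of $\operatorname{Sym}(Q)$ on the functions of mean zero on $Q$ is absolutely irreducible, and $W_S$ is the external tensor product of $\ell$ copies of this representation. Hence the action on $W_S$ is irreducible.

By Lemma~\ref{lemma:stable}, every sublattice of $\kappa^{\ell/2}\Lambda_S$ has determinant at least~$1$. Since $r\le q^d$ and $\ell\le d$, Theorem~\ref{thm:rsd} gives $\Theta_{\Lambda_S}(\beta_d)\le3/2$. Consequently,
\[
\sum_{0\ne v\in\Lambda_S}\e^{-s\beta_d\norm v^2}\le\Bigl(\sum_{0\ne v\in\Lambda_S}\e^{-\beta_d\norm v^2}\Bigr)^s\le2^{-s}.\qedhere
\]
\end{proof}

\subsection{An encoding by levels}

We prove slightly more than is needed for $N_q(n,d)$: the components above level $d$ need not vanish, as long as they are prescribed.

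\begin{proposition}\label{prop:levels}
Let $n,d\ge1$, and let $\FF$ be a nonempty set of Boolean functions on $Q^n$ such that $f_S=f'_S$ for all $f,f'\in\FF$ and all $S$ with $|S|>d$. Then
\[
\ln|\FF|\le1+\beta_d\,d\log_2(n+1)=O\bigl(d^3\kappa^d\ln(n+1)\bigr).
\]
\end{proposition}

\begin{proof}
Put $s=d\log_2(n+1)\ge1$ and $\alpha=s\beta_d$. For $-1\le\ell\le d$, call two members of $\FF$ $\ell$-equivalent if they have the same components $f_S$ for all $|S|>\ell$. We claim that every $\ell$-equivalence class $\mathcal C$ satisfies
\begin{equation}\label{eq:claim}
\sum_{f\in\mathcal C}\exp\Bigl(-\alpha\sum_{|S|\le\ell}\norm{f_S}^2\Bigr)\le\prod_{|S|\le\ell}\Theta_{\Lambda_S}(\alpha).
\end{equation}

For $\ell=-1$, the class is a singleton and both sides equal~$1$. Let $\ell\ge0$, and fix $g\in\mathcal C$. For each $f\in\mathcal C$, the function $f-g$ is integer-valued and has degree at most $\ell$. By~\eqref{eq:coeff} and Lemma~\ref{lemma:top},
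\[
f_S\in g_S+\Lambda_S\qquad\text{whenever }|S|=\ell.
\]
The values of the tuple $(f_S:|S|=\ell)$ partition $\mathcal C$ into $(\ell-1)$-equivalence classes. Applying the induction hypothesis to each of them, we find that the left-hand side of~\eqref{eq:claim} is at most
\[
\prod_{|S|<\ell}\Theta_{\Lambda_S}(\alpha)\cdot\prod_{|S|=\ell}\ \sum_{v\in g_S+\Lambda_S}\e^{-\alpha\norm v^2}.
\]
The claim now follows from~\eqref{eq:coset}.

The whole of $\FF$ is a single $d$-equivalence class, and $\sum_S\norm{f_S}^2\le1$ for every $f\in\FF$. There are at most $(n+1)^d=2^s$ sets $S$ with $|S|\le d$. So~\eqref{eq:claim} and Lemma~\ref{lemma:theta} yield
\[
|\FF|\,\e^{-\alpha}\le(1+2^{-s})^{2^s}\le\e.\qedhere
\]
\end{proof}

\subsection{Upper bound}

To separate the dependence on $n$ from the term $\kappa^d$, we bound the number of relevant coordinates. The argument is that of Nisan and Szegedy~\cite{NS}.

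\begin{lemma}\label{lemma:junta}
For $d\ge1$, a Boolean function on $Q^n$ of degree at most $d$ depends on at most $dq^d/2$ coordinates.
\end{lemma}

\begin{proof}
Let $I_i=\sum_{S\ni i}\norm{f_S}^2$. This is the expected variance of $f$ on a random line in direction $i$. Since $f$ is Boolean,
\[
\sum_iI_i=\sum_S|S|\,\norm{f_S}^2\le d\operatorname{Var}f\le d/4.
\]
Suppose that $f$ depends on coordinate $i$. Then for some $b\in Q^*$ the function $f|_{x_i=b}-f|_{x_i=0}$ is nonzero, and it has degree at most $d-1$. By Lemma~\ref{lemma:support}, $f$ is nonconstant on at least a $q^{1-d}$ fraction of the lines in direction $i$. On each such line its variance is at least $(q-1)/q^2\ge1/(2q)$. Hence $I_i\ge q^{-d}/2$, and the lemma follows.
\end{proof}

\begin{proof}[Proof of Theorems~\ref{thm:main} and~\ref{thm:binary}]
Lemmas~\ref{lemma:lower} and~\ref{lemma:address} bound $\ln N_q(n,d)$ from below by each of the two terms in Theorem~\ref{thm:main}, up to a factor $\exp(O(\sqrt{d\ln d}))$. This proves the lower bound.

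If $n\le d/p$, the upper bound follows from $\ln N_q(n,d)\le q^n$. For the remaining case, let $M=\lfloor dq^d/2\rfloor$. We have $N_q(n,d)\le n^MN_q(M,d)$, by Lemma~\ref{lemma:junta} if $n\ge M$ and by monotonicity if $n<M$. Applying Proposition~\ref{prop:levels} with $M$ variables, we obtain
\begin{equation}\label{eq:upper}
\ln N_q(n,d)\le\tfrac12dq^d\ln n+O(d^4\kappa^d).
\end{equation}
As $\kappa^d=q^{d/p}$, this proves Theorem~\ref{thm:main}. Theorem~\ref{thm:binary} is the case $q=2$, since $2^d\ln n\le4^d$ in the stated range.
\end{proof}

\section{Resilient functions and learning}\label{sec:applications}

Throughout this section $q=2$, so that $p=1/2$ and $\kappa=4$.

\begin{proof}[Proof of Theorem~\ref{thm:resilient}]
Let $d=n-k-1$. For a Boolean function $f$, let $g=f\oplus x_1\oplus\cdots\oplus x_n$, and write $F=(-1)^f$ and $G=(-1)^g=1-2g$. The Fourier coefficients of these functions are related by $\widehat G(S)=\widehat F([n]\setminus S)$.

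The function $f$ is correlation-immune of order $k$ if and only if $\widehat F(S)=0$ for $1\le|S|\le k$~\cite{XM}. It is $k$-resilient if and only if, in addition, $\widehat F(\emptyset)=0$. Hence $f$ is $k$-resilient if and only if $g$ has degree at most $d$, and so
\[
C(n,k)\ge R(n,k)=N_2(n,d).
\]
If $d\ge1$, then Lemma~\ref{lemma:lower} and~\eqref{eq:n0} give
\[
\log_2\log_2R(n,k)\ge\min\{n,2d\}-O\bigl(\sqrt{n\ln n}\bigr).
\]
If $d=0$, then $R(n,k)=2$ and the same bound holds.

For the upper bound, let $f$ be correlation-immune of order $k$. Then $g_S=0$ for $d<|S|<n$, while $g_{[n]}$ is determined by the mean of $f$. That mean takes at most $2^n+1$ values. For each of them, we apply Proposition~\ref{prop:levels} with $d+1$ in place of $d$, and obtain
\[
\ln C(n,k)\le\ln(2^n+1)+O\bigl(n^34^d\ln(n+1)\bigr).
\]
Together with $C(n,k)\le2^{2^n}$, this gives $\log_2\log_2C(n,k)\le\min\{n,2d\}+O(\ln n)$.
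\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:learning}]
Let $N=N_2(n,d)$. Read $f$ at $T=\lceil32\ln(2N)\rceil$ independent uniform points, and output any Boolean function of degree at most $d$ that agrees with what was read. The probability that some candidate at distance more than $1/32$ from $f$ agrees with all these values is at most $N(31/32)^T\le1/2$. The upper bound thus follows from Theorem~\ref{thm:binary}.

For the lower bound, let $m=n_0(d)\le n$, and let $\FF$ be the set of Boolean functions of degree at most $d$ that depend only on the first $m$ coordinates. By Lemma~\ref{lemma:lower}, $\log_2|\FF|\ge2^m/2$. Given an algorithm that reads at most $T$ values, we can fix its random choices so that it succeeds on at least half of $\FF$. It then has at most $2^T$ possible outputs.

Two members of $\FF$ that are within distance $1/32$ of the same output are within distance $1/16$ of each other. The binary entropy of $1/16$ is less than $0.34$, so a single output is successful for at most
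\[
\sum_{i\le2^m/16}\binom{2^m}i\le2^{0.34\cdot2^m}
\]
members of $\FF$. It follows that $T\ge0.16\cdot2^m-1$, and $m=2d-O(\sqrt{d\ln d})$.
\end{proof}

\section{Final remarks}

Theorem~\ref{thm:main} determines the exponential order of $\ln N_q(n,d)$ for all $n\ge d$, but not its order of magnitude. For $d/p\le n\le q^d$, Lemma~\ref{lemma:lower} and~\eqref{eq:upper} give
\[
\frac dp-O\bigl(\sqrt{d\ln d}\bigr)\le\log_q\ln N_q(n,d)\le\frac dp+O(\ln d),
\]
and we have not determined the second-order term.

The two bounds lose information in different ways. The gluing argument stops once the linear conditions that define degree $d$ have used up the $q^n$ available bits. The proof of Proposition~\ref{prop:levels} uses only that a Boolean function is integer-valued and has norm at most~$1$. We suspect that the second loss is the larger one.

\begin{conjecture}
For fixed $q\ge2$ and uniformly for $d/p\le n\le q^d$,
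\[
\log_q\ln N_q(n,d)=\frac{qd}{q-1}-\Theta\bigl(\sqrt{d\ln d}\bigr)\qquad\text{as }d\to\infty.
\]
\end{conjecture}

Finally, every correlation-immune function counted by our lower bound is balanced. For $k>n/2$, our construction therefore says nothing about the number of unbalanced ones, which can be nonconstant only when $k\le2n/3-1$~\cite{FDF}.

\begin{thebibliography}{99}

\bibitem{CCCS}
P.~Camion, C.~Carlet, P.~Charpin, and N.~Sendrier.
On correlation-immune functions.
In \emph{Advances in Cryptology, CRYPTO '91}, Lecture Notes in Comput. Sci. 576, 86--100. Springer, 1992.

\bibitem{CGGMR}
E.~R. Canfield, Z.~Gao, C.~Greenhill, B.~D. McKay, and R.~W. Robinson.
Asymptotic enumeration of correlation-immune boolean functions.
\emph{Cryptogr. Commun.} 2 (2010), 111--126.

\bibitem{CHS}
J.~Chiarelli, P.~Hatami, and M.~Saks.
An asymptotically tight bound on the number of relevant variables in a bounded degree Boolean function.
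\emph{Combinatorica} 40 (2020), 237--244.

\bibitem{Deng}
J.~Deng.
Counting subcube partitions with a bound on the dimension.
arXiv:2612.24354, 2026.

\bibitem{EIS}
A.~Eskenazis, P.~Ivanisvili, and L.~Streck.
Low-degree learning and the metric entropy of polynomials.
\emph{Discrete Anal.}, 2023.

\bibitem{FDF}
D.~G. Fon-Der-Flaass.
A bound on correlation immunity.
\emph{Sib. Elektron. Mat. Izv.} 4 (2007), 133--135.

\bibitem{Grayson}
D.~R. Grayson.
Reduction theory using semistability.
\emph{Comment. Math. Helv.} 59 (1984), 600--634.

\bibitem{GKW}
M.~Guo, P.~Kuang, and Y.~Wang.
On some problems of subcube partitions.
arXiv:2612.06977, 2026.

\bibitem{KLP}
G.~Kuperberg, S.~Lovett, and R.~Peled.
Probabilistic existence of regular combinatorial structures.
\emph{Geom. Funct. Anal.} 27 (2017), 919--972.

\bibitem{NS}
N.~Nisan and M.~Szegedy.
On the degree of Boolean functions as real polynomials.
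\emph{Comput. Complexity} 4 (1994), 301--313.

\bibitem{ODonnell}
R.~O'Donnell.
\emph{Analysis of Boolean Functions}.
Cambridge University Press, 2014.

\bibitem{Potapov}
V.~N. Potapov.
A lower bound on the number of Boolean functions with median correlation immunity.
In \emph{XVI International Symposium on Problems of Redundancy in Information and Control Systems}. IEEE, 2019.

\bibitem{RSD}
O.~Regev and N.~Stephens-Davidowitz.
A reverse Minkowski theorem.
\emph{Ann. of Math.} 199 (2024), 1--49.

\bibitem{Siegenthaler}
T.~Siegenthaler.
Correlation-immunity of nonlinear combining functions for cryptographic applications.
\emph{IEEE Trans. Inform. Theory} 30 (1984), 776--780.

\bibitem{XM}
G.-Z. Xiao and J.~L. Massey.
A spectral characterization of correlation-immune combining functions.
\emph{IEEE Trans. Inform. Theory} 34 (1988), 569--571.

\end{thebibliography}

\end{document}
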